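# COUNTING KÄHLER-EINSTEIN MANIFOLDS OF NEGATIVE SCALAR CURVATURE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the compact Kähler-Einstein manifolds of dimension $n\ge2$ with $\mathrm{Ric}(g)=-g$ and volume at most $V$. We prove that the number of irreducible components of their moduli space lies between $V^{cV}$ and $V^{CV}$, where $c,C>0$ depend only on $n$. The same bounds hold for the number of diffeomorphism types and for the total Weil-Petersson volume. The bound on the number of components also holds for all surfaces of general type. As a further application, we bound the number of non-isotrivial families of curves in the geometric Shafarevich conjecture, with the optimal order of growth in the genus of the fibre.

**Contents**

1. Introduction
2. Degrees and Severi varieties
3. A degree estimate for jets
4. Hilbert schemes and proof of Theorem 1.4
5. Proof of Theorem 1.1
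6. The Weil-Petersson metric and proof of Theorem 1.2
7. Families of curves and proof of Theorem 1.3

## 1. Introduction

Once a moduli space of Einstein metrics has been compactified, the next problem is to measure it. In real dimension two there is one moduli space $\mathcal M_g$ for each genus. Its Weil-Petersson volume equals $(2g)!$ up to a factor exponential in $g$, by work of Grushevsky [Gr] and Schumacher-Trapani [ST]. For hyperbolic manifolds of a fixed dimension at least four, Burger, Gelander, Lubotzky and Mozes [BGLM] showed that the number with volume at most $V$ lies between $V^{cV}$ and $V^{CV}$. In both cases the logarithm of the answer is comparable to $V\log V$. The upper bounds come from cell decompositions, which are available because the curvature is constant.

For general Einstein metrics there is no such bound. Dehn filling produces infinitely many closed Einstein four-manifolds with $\mathrm{Ric}(g)=-g$ and bounded volume [An]. There is a similar phenomenon for singular Kähler-Einstein surfaces [LLL].

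Smooth Kähler-Einstein manifolds behave better. Song, Sturm and Wang [SSW] proved that a sequence of them with negative Einstein constant and bounded volume subconverges, without loss of volume, to the log terminal locus of a semi-log canonical model. They also proved that the Weil-Petersson volume of the moduli space is finite. In this paper we determine how the size of this moduli space grows with the volume bound.

By the Aubin-Yau theorem, the manifolds in question are those with ample canonical bundle. Their Riemannian volume is a dimensional multiple of $K_X^n$.

**Definition 1.1.** Let $\mathcal K(n,V)$ be the set of $n$-dimensional projective manifolds with $K_X$ ample and $K_X^n\le V$. Let $\nu(n,V)$ be the number of irreducible components of its coarse moduli space.

The limits in [SSW] have singular points and collapsed ends, so there is no bound on curvature or injectivity radius in $\mathcal K(n,V)$. The known estimates for $\nu(n,V)$ come instead from Chow varieties. Catanese [Ca] initiated their study and obtained the bound $V^{CV^2}$ for regular surfaces. Kollár's estimate [K1, Exercise I.3.28] gives $V^{CV^{n+1}}$ in general. These are the best upper bounds known to us. In the other direction, Manetti [Ma] found $V^{c\log V}$ deformation types of simply connected surfaces.

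Our first result gives the true order of growth.

**Theorem 1.1.** *For each $n\ge2$ there exist $c,C>0$ such that, for all sufficiently large $V$,*
$$V^{cV}\le \nu(n,V)\le V^{CV}.$$
*Moreover:*

1. *The same bounds hold for the numbers of deformation types, diffeomorphism types and fundamental groups of manifolds in $\mathcal K(n,V)$.*
2. *The same bounds hold for the number of irreducible components of the Gieseker moduli space of all surfaces of general type with $K^2\le V$.*

Our second result is the quantitative form of the finiteness of the Weil-Petersson volume. For a $k$-dimensional irreducible component $Z$ of the moduli space, put
$$\mathrm{Vol}_{WP}(Z)=\frac1{k!}\int_Z\omega_{WP}^k .$$
A point has volume one. The normalization of $\omega_{WP}$ is recalled in §6.

**Theorem 1.2.** *For each $n\ge 2$ there exist $c,C>0$ such that, for all sufficiently large $V$,*
$$V^{cV}\le\max_Z\mathrm{Vol}_{WP}(Z)\le\sum_Z\mathrm{Vol}_{WP}(Z)\le V^{CV},$$
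*where $Z$ runs over the irreducible components of the moduli space of $\mathcal K(n,V)$.*

The method also applies to the geometric Shafarevich conjecture. Parshin [Pa] and Arakelov [Ar] proved that a fixed curve carries only finitely many non-isotrivial smooth families of curves of a given genus $h\ge2$. Caporaso [Cp] showed that their number is uniformly bounded, and Heier [He] made the bound effective using the general estimates for Chow varieties.

**Theorem 1.3.** *There is an absolute constant $C$ with the following property. Let $B$ be a smooth projective curve of genus $q$, let $S\subset B$ consist of $s$ points, and let $h\ge2$. Up to isomorphism, the number of non-isotrivial smooth projective families of curves of genus $h$ over $B\setminus S$ is at most*
$$v^{Cv},\qquad v=h(q+s+1).$$
*For a suitable fixed pair $(B,S)$ and some $c>0$, this number is at least $h^{ch}$ for infinitely many $h$.*

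The new content of these theorems is in the upper bounds. The lower bounds adapt the covering argument of [BGLM] and the estimate of [ST]. All three upper bounds rest on one estimate for Hilbert schemes. The sectional genus of a normal projective variety is the genus of a general linear curve section.

**Theorem 1.4.** *Let $\mathcal H$ be the open subscheme of the Hilbert scheme of $\mathbb P^N$ which parametrizes normal varieties of dimension $n\ge1$, degree $d\ge2$ and sectional genus $g$. Put $\kappa=1+g/d$. Then $\mathcal H$ has at most*
$$d^{\,C\kappa^nd}$$
*irreducible components, where $C$ depends only on $N$.*

When $g$ is comparable to $d^2$ this has the order of Kollár's bound. For pluricanonical embeddings $\kappa$ is bounded, and the exponent becomes linear in $d$.

Here is the idea of the proof. Bézout's theorem gives a bound whose exponent is the number of unknowns. The usual equations have about $d^{n+1}$ unknowns, although $\mathcal H$ has dimension $O(d)$ when $\kappa$ is bounded. We construct an ambient variety of the right dimension and of small degree.

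To do so, we project $X$ to a hypersurface and slice it by planes. This turns $X$ into a polynomial map from $\mathbb C^{n-1}$ to the closure of a Severi variety of nodal plane curves. The Severi variety has dimension $O(d)$, and enumerative geometry shows that it has degree $d^{O(d)}$. Nodal curves of small genus have no adjoints of low degree, so the map is determined by a jet of bounded order. Finally, its remaining Taylor coefficients are rational functions of that jet whose degrees grow only polynomially in $d$.

Several ingredients are borrowed. The calculus of degrees is due to Heintz [Hz]. Kronecker's parametrization and power series lifting are standard in computational elimination theory [GLS]. The use of negative twists of a normal bundle to control extensions of a linear section goes back to Zak and L'vovsky [Lv].

We do not determine the constant in the exponent. Also, our examples for Theorem 1.1 have large fundamental groups, so the following question remains open.

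**Question 1.1.** Is the number of deformation types of simply connected manifolds in $\mathcal K(n,V)$ at most $e^{CV}$?

The paper is organized as follows. In §2 we collect the facts about Severi varieties, and in §3 we prove the estimate for jets. Theorem 1.4 is proved in §4. Theorems 1.1, 1.2 and 1.3 are proved in §5, §6 and §7. We work over $\mathbb C$ throughout.

## 2. Degrees and Severi varieties

For a constructible subset $Y$ of an affine space, $\deg Y$ denotes the sum of the degrees of all irreducible components of its closure, of every dimension. It bounds the number of components. We use Bézout's inequality in the following form (cf. [Hz]).

**Lemma 2.1.** *Let $Y$ be a closed algebraic set of dimension at most $k$, and let $D\ge1$.*

1. *If $Y'$ is Zariski open in a subset of $Y$ defined by any number of polynomials of degree at most $D$, then $\deg Y'\le D^k\deg Y$.*
2. *If $\phi=(P_1/Q,\dots,P_l/Q)$, where $P_i$ and $Q$ have degree at most $D$, then $\deg\phi(Y\setminus\{Q=0\})\le D^k\deg Y$.*

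*Proof.* We may assume that $Y$ is irreducible. For (1), either all the polynomials vanish on $Y$, or one of them cuts out a subset of smaller dimension and of degree at most $D\deg Y$. Now use induction on $k$.

For (2), a general affine subspace of complementary dimension meets the closure of the image in as many points as its degree, and these points lie in the image. Its preimage has at least that many components, so (1) applies. ∎

Fix $d\ge2$ and $0\le g\le\binom{d-1}2$, and put $\delta=\binom{d-1}2-g$. Let $\mathcal P_k$ be the space of polynomials in $x,y$ of degree at most $k$. We identify $\mathcal P_d$ with the ternary forms of degree $d$. Let
$$\Sigma\subset\mathcal P_d$$
be the locally closed set of irreducible forms whose curves have exactly $\delta$ nodes and no other singularities. It is the cone over the Severi variety.

**Lemma 2.2.** *The set $\Sigma$ is smooth of dimension $3d+g$, and $T_f\Sigma$ consists of the forms vanishing at the nodes of $f$. There is a polynomial map $\Phi:\mathcal P_d\to\mathbb C^l$ of degree at most $3d^2$ which vanishes on $\Sigma$ and satisfies*
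$$\ker d\Phi_f=T_f\Sigma\qquad\text{for all }f\in\Sigma .$$

*Proof.* If $\delta=0$, take $\Phi=0$. Otherwise let $p_1,\dots,p_\delta$ be the nodes of $f$. In an affine chart at $p_j$, a form $f'$ near $f$ has a unique critical point near $p_j$. Its critical value $c_j(f')$ is holomorphic in $f'$, with differential $h\mapsto h(p_j)$ at $f$.

By Severi's theorem the nodes impose independent conditions on forms of degree $d$ [HM]. So the $c_j$ are part of a coordinate system, and $\Sigma=\{c_1=\dots=c_\delta=0\}$ near $f$. This proves the first assertion.

The discriminant of ternary forms is an irreducible polynomial of degree $3(d-1)^2$. Near $f$ it is therefore a unit times $c_1\cdots c_\delta$. Its partial derivatives of order less than $\delta$ generate the ideal $(c_1,\dots,c_\delta)$ in the analytic local ring. Take these derivatives as the components of $\Phi$. ∎

**Lemma 2.3.** $\deg\Sigma\le d^{\,17(d+g)}$.

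*Proof.* The degree of $\Sigma$ is the number $N_{d,g}$ of irreducible plane curves of degree $d$ and genus $g$ through $3d+g-1$ general points. We use the formula of Brugallé-Mikhalkin, in the form of [FM, Theorem 1.6]:
$$N_{d,g}=\sum_{\mathcal D}\ \#\{\text{markings of }\mathcal D\}\prod_{e\in\mathcal D}w(e)^2 .$$

Here $\mathcal D$ runs over the connected graphs on $\{1,\dots,d\}$ with $d+g-1$ edges, directed increasingly and carrying positive integer weights $w(e)$. At each vertex the outgoing weight minus the incoming weight is required to be at most $1$. Markings are equivalence classes of certain linear orders on a set of $3d+g-1$ elements attached to $\mathcal D$.

Summing the vertex condition over $\{1,\dots,i\}$ shows that every weight is at most $d$. So there are at most $d^{3(d+g)}$ weighted graphs, and each product is at most $d^{2(d+g)}$. Since $3d+g\le d^4$, the number of markings is at most $(3d+g-1)!\le d^{12(d+g)}$. ∎

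**Lemma 2.4.** *If $k\ge4+2g/d$, then $T_f\Sigma\cap\mathcal P_{d-k}=0$ for all $f\in\Sigma$.*

*Proof.* A nonzero element of the intersection is a form $x_0^kh$ vanishing at the nodes, where $x_0=0$ is the line at infinity. Then $x_0h$ also vanishes at the nodes. It has degree $d-k+1<d$, so it is prime to $f$. Bézout's theorem gives
$$d(d-k+1)\ge2\delta=d^2-3d+2-2g .$$
Thus $(k-4)d\le2g-2$, contrary to the assumption. ∎

## 3. A degree estimate for jets

In this section $\Sigma\subset\mathbb C^p$ is any smooth locally closed algebraic set of pure dimension $\sigma$. We are given a polynomial map $\Phi:\mathbb C^p\to\mathbb C^l$ of degree at most $D$, where $D\ge 1$, with $\ker d\Phi_f=T_f\Sigma$ for all $f\in\Sigma$.

Let $A$ be a finite set of multi-indices which contains $0$ and is closed under decreasing an entry. For each nonzero $a\in A$, fix a linear subspace $W_a\subset\mathbb C^p$. Call $a$ *free* if $W_a\cap T_f\Sigma\ne0$ for some $f\in\Sigma$.

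**Definition 3.1.** Let $J$ be the set of tuples $(f_a)_{a\in A}$ such that $f_0\in\Sigma$, $f_a\in W_a$ for $a\ne0$, and the coefficient of $u^a$ in
$$\Phi\Big(\sum_{b\in A}f_bu^b\Big)$$
vanishes for every $a\in A$.

**Proposition 3.1.** *Suppose there are $e$ free indices, and put $\mu=\sigma(1+e)$. Then $J$ is contained in a closed algebraic set $\mathcal Y$ with*
$$\dim\mathcal Y\le\mu,\qquad\deg\mathcal Y\le(4|A|^2pD)^\mu\deg\Sigma .$$

The exponent $\mu$ counts only the free indices. The size of $A$ and the ambient dimension $p$ appear only in the base.

*Proof.* Choose a point on each irreducible component of $J$, and let $\Sigma_0\subset\Sigma$ be the finite set of their entries $f_0$. Choose a linear map $P:\mathbb C^p\to\mathbb C^\sigma$ which is injective on $T_f\Sigma$ for all $f\in\Sigma_0$. For $a\ne0$, let $P_a=P$ if $a$ is free and $P_a=0$ otherwise. Then
$$L_a(f)=(d\Phi_f,P_a):W_a\longrightarrow\mathbb C^l\oplus\mathbb C^\sigma$$
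is injective for $f\in\Sigma_0$.

Choose linear maps $B_a:\mathbb C^l\oplus\mathbb C^\sigma\to W_a$ such that $B_aL_a(f)$ is invertible for all $f\in\Sigma_0$. Put
$$\Delta(f)=\prod_{a\ne0}\det\big(B_aL_a(f)\big),\qquad K_a(f)=\Delta(f)\big(B_aL_a(f)\big)^{-1}B_a .$$
By Cramer's rule, $\Delta$ and the entries of $K_a$ are polynomials of degree at most $|A|pD$. By the choice of $\Sigma_0$, the set $J'=J\cap\{\Delta(f_0)\ne0\}$ is dense in $J$.

The equation with index $a\ne0$ in Definition 3.1 reads $d\Phi_{f_0}(f_a)=-\rho_a$, where
$$\rho_a=\sum_{j\ge2}\frac1{j!}\sum_{\substack{b_1+\dots+b_j=a\\ b_i\ne0}}d^j\Phi_{f_0}(f_{b_1},\dots,f_{b_j}).$$
Put $\zeta_a=P_af_a$. On $J'$ we then have
$$f_a=\Delta(f_0)^{-1}K_a(f_0)(-\rho_a,\zeta_a).\tag{3.1}$$

Let $E=|A|pD+D$, and let $\zeta\in\mathbb C^{\sigma e}$ be the collection of the $\zeta_a$ with $a$ free. We claim that there are polynomials $U_a$ such that, on $J'$,
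$$f_a=\frac{U_a(f_0,\zeta)}{\Delta(f_0)^{2|a|-1}},\qquad\deg U_a\le(2|a|-1)E.\tag{3.2}$$

We use induction on $|a|$. A term of $\rho_a$ with $j$ factors has denominator $\Delta^{2|a|-j}$ and a numerator of degree at most $(2|a|-j)E+D$. Since $j\ge2$, we can write it with denominator $\Delta^{2|a|-2}$ and a numerator of degree at most $(2|a|-2)E+D$. We can write $\zeta_a$ in the same form. Multiplying by $\Delta^{-1}K_a$ as in (3.1) proves (3.2).

Since $|a|<|A|$, the set $J'$ lies in the image of $\overline\Sigma\times\mathbb C^{\sigma e}$ under a rational map whose numerators and common denominator have degree at most $2|A|E\le4|A|^2pD$. Let $\mathcal Y$ be the closure of this image. It contains $J$, and Lemma 2.1(2) gives the bound on its degree. ∎

## 4. Hilbert schemes and proof of Theorem 1.4

In this section $C$ denotes constants depending only on $N$. Put $r=N-n-1$ and write the affine coordinates of $\mathbb P^N$ as
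$$(x,t,y,w),\qquad t\in\mathbb C^{n-1},\quad w\in\mathbb C^r .$$
Let $\pi:\mathbb P^N\dashrightarrow\mathbb P^n$ be the linear projection to $(x,t)$, and let $\Lambda$ be its centre.

We first describe a parameter space with equations of small degree. Consider tuples $z=(F,G_1,\dots,G_r)$ of polynomials in $(x,t,y)$ of total degree at most $d$, where $F$ is monic of degree $d$ in $y$ and $\deg_yG_j<d$. With a new variable $W$, put
$$R=\mathrm{Res}_y(F,F_y),\qquad R_j=\mathrm{Res}_y(F,WF_y+G_j).$$

**Definition 4.1.** Let $\mathcal V$ be the set of such $z$ for which $R$ is not identically zero and $R_j=R\chi_j$ for polynomials $\chi_j(x,t,W)$ of total degree at most $d$. For $z\in\mathcal V$, let $X_z\subset\mathbb P^N$ be the closure of
$$\{R\ne0,\quad F=0,\quad w_j=-G_j/F_y\ \ (1\le j\le r)\}.\tag{4.1}$$

The polynomial $\chi_j$ is monic of degree $d$ in $W$. Its roots are the values of $w_j$ on the fibres of (4.1) over $(x,t)$.

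**Lemma 4.1.** *The set $\mathcal V$ is Zariski open in a set defined by polynomials of degree at most $d^C$.*

*Proof.* The coefficients of $R$ and $R_j$ have degree at most $2d$ in $z$. If $R\not\equiv0$, its products with the $\ell=\binom{d+n+1}{n+1}$ monomials in $(x,t,W)$ of degree at most $d$ are linearly independent. So $R_j$ lies in their span exactly when certain minors of size $\ell+1$ vanish. ∎

**Lemma 4.2.** *Each $X_z$ has pure dimension $n$ and degree $d$, and is disjoint from $\Lambda$. Let $T$ be a smooth irreducible curve and $z:T\to\mathcal V$ a morphism. Then there is a flat family $\mathcal X\subset\mathbb P^N\times T$ whose fibre $\mathcal X_s$ has support $X_{z(s)}$. If $X_{z(s)}$ is a normal variety, then $\mathcal X_s=X_{z(s)}$ as schemes.*

*Proof.* The coefficients of $\chi_j$ are regular functions on $T$, since they solve an everywhere injective linear system. Formula (4.1) defines a finite étale cover $\mathcal X'$ of degree $d$ of the set $U=\{R\ne0\}\subset\mathbb C^n\times T$. Let $\mathcal X$ be its closure with the reduced structure. All its components dominate $T$, so it is flat over $T$.

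The homogenizations of $F$ and of $\chi_j(x,t,w_j)$ vanish on $\mathcal X$. On $\Lambda$ they restrict to $y^d$ and $w_j^d$, which have no common zero there. So $\mathcal X$ misses $\Lambda\times T$ and is finite over $\mathbb P^n\times T$. A constant map $z$ gives the first assertion.

Every component of $\mathcal X_s$ has dimension $n$, so it dominates $\mathbb P^n$ and meets $\mathcal X'$. Hence $\mathcal X_s$ is generically reduced with support $X_{z(s)}$.

Suppose that $X_{z(s)}$ is a normal variety. The cover $\mathcal X'\to U$ is connected over the slice $U_s$, so $\mathcal X$ is irreducible. Hironaka's lemma [Ha, Lemma III.9.12] says that a generically reduced Cartier divisor on a variety is reduced if its support is irreducible and normal. Apply it to $\mathcal X_s$. ∎

**Definition 4.2.** A variety $X\in\mathcal H$ is *in general position* if the following hold.

1. $X\cap\Lambda=\emptyset$.
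2. The scheme-theoretic linear section of $X$ given by $t=0$ is a smooth connected curve.
3. The projection to $(x,y)$ maps this curve birationally onto a nodal plane curve.

These conditions define an open subset $\mathcal H^\circ\subset\mathcal H$. A normal variety is smooth in codimension one, so it satisfies them after a general linear change of coordinates. Every irreducible component of $\mathcal H$ is invariant under such changes, so $\mathcal H^\circ$ is dense. We give it the reduced structure.

For $X\in\mathcal H^\circ$ and $\epsilon\in\mathbb C^r$, define
$$F^\epsilon(x,t,y)=\prod_{p\in X\cap\pi^{-1}(x,t)}\big(y-y(p)-\epsilon\cdot w(p)\big),$$
where the points are counted with their local degrees. The coefficient of $y^{d-i}$ is a section of $\mathcal O_{\mathbb P^n}(i)$. Thus $F^\epsilon$ has total degree at most $d$ in $(x,t,y)$. Put
$$\Theta(X)=(F,G_1,\dots,G_r),\qquad F=F^0,\qquad G_j=\frac{\partial F^\epsilon}{\partial\epsilon_j}\Big|_{\epsilon=0}.$$
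The polynomial $F^\epsilon$ is a specialization of the Chow form of $X$, normalized by its nonzero value at $\Lambda$. So $\Theta$ is a morphism.

On $X$ we have $G_j=-w_jF_y$, and these values determine $G_j$ because $\deg_yG_j<d$. The quotient $R_j/R$ is the polynomial $\prod_p(W-w_j(p))$, which has total degree at most $d$. It follows that
$$\Theta(X)\in\mathcal V,\qquad X_{\Theta(X)}=X,\qquad\Theta(X_z)=z\ \text{ if }z\in\mathcal V\text{ and }X_z\in\mathcal H^\circ.\tag{4.2}$$
In particular $\Theta$ is injective.

**Proposition 4.1.** *The set $\Theta(\mathcal H^\circ)$ lies in a closed algebraic set $\mathcal Y$ with*
$$\dim\mathcal Y\le C\kappa^nd,\qquad\deg\mathcal Y\le d^{\,C\kappa^nd}.$$

*Proof.* Let $X\in\mathcal H^\circ$. For small $t$, the corresponding linear section of $X$ is a smooth connected curve of genus $g$. For small $(t,\epsilon)$, its map to $\mathbb P^2$ given by $(x,y+\epsilon\cdot w)$ is a small deformation of an immersion with only ordinary double points. So it is again such an immersion, and
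$$F^\epsilon(\,\cdot\,,t,\,\cdot\,)\in\Sigma\qquad\text{for small }(t,\epsilon).\tag{4.3}$$

Expand
$$F^\epsilon=\sum f_{(\alpha,\beta)}(x,y)\,t^\alpha\epsilon^\beta .$$
The bound on the total degree gives $f_{(\alpha,\beta)}\in\mathcal P_{d-|\alpha|}$. The point $\Theta(X)$ is the collection of coefficients with indices in
$$A=\{(\alpha,\beta):|\alpha|\le d,\ |\beta|\le1\}.$$
By (4.3) it belongs to the set $J$ of Definition 3.1, formed with the map $\Phi$ of Lemma 2.2 and the spaces $W_{(\alpha,\beta)}=\mathcal P_{d-|\alpha|}$.

By Lemma 2.4, a free index satisfies $|\alpha|<4\kappa$. Hence in Proposition 3.1 we have
$$1+e\le N(5\kappa)^{n-1},\qquad\sigma=3d+g\le3\kappa d,\qquad\mu\le C\kappa^nd .$$
The numbers $|A|$, $p$ and $D$ are at most $d^C$, and $\deg\Sigma\le d^{17\kappa d}$ by Lemma 2.3. Proposition 3.1 now gives the result. ∎

The next statement contains Theorem 1.4.

**Theorem 4.1.** *Let $\mathcal H_i$ be the irreducible components of $\mathcal H$, and let $\mathcal W_i$ be the closure of $\Theta(\mathcal H_i\cap\mathcal H^\circ)$. Then $\Theta$ is birational from $\mathcal H_i$ to $\mathcal W_i$, and*
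$$\dim\mathcal W_i\le C\kappa^nd,\qquad\sum_i\deg\mathcal W_i\le d^{\,C\kappa^nd}.$$

*Proof.* Since $\Theta$ is an injective morphism, it is birational on each component, and the $\mathcal W_i$ are distinct.

Choose $X\in\mathcal H_i\cap\mathcal H^\circ$ lying on no other component. Take an irreducible curve in $\mathcal V$ through $\Theta(X)$, and apply Lemma 4.2 to its normalization. We obtain a flat family with $X$ as a fibre. The nearby fibres lie in $\mathcal H_i\cap\mathcal H^\circ$, so the curve lies in $\mathcal W_i$ by (4.2).

Every irreducible subvariety of $\mathcal V$ of positive dimension through $\Theta(X)$ is a union of such curves. Therefore $\mathcal W_i\cap\mathcal V$ is an irreducible component of $\mathcal V$. It is contained in $\mathcal Y$, so it is also an irreducible component of $\mathcal Y\cap\mathcal V$. By Lemma 2.1(1), Lemma 4.1 and Proposition 4.1,
$$\sum_i\deg\mathcal W_i\le\deg(\mathcal Y\cap\mathcal V)\le d^{\,C\dim\mathcal Y}\deg\mathcal Y\le d^{\,C\kappa^nd}.\qquad∎$$

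## 5. Proof of Theorem 1.1

In this section and the next, constants depend only on $n$.

**The upper bound.** Demailly [De] proved that $2K_X+12n^nL$ is very ample for every ample line bundle $L$ on a projective $n$-manifold. So $mK_X$ is very ample for $X\in\mathcal K(n,V)$, with $m=12n^n+2$. A general choice of $2n+2$ sections embeds $X$ in $\mathbb P^{2n+1}$. By adjunction,
$$d=m^nK_X^n\le CV,\qquad2g-2=\Big(n-1+\frac1m\Big)d,\qquad\kappa\le n+2.\tag{5.1}$$
At most $V$ pairs $(d,g)$ occur.

Let $Z$ be an irreducible component of the moduli space. Choose a family over an irreducible base whose moduli map dominates $Z$. After shrinking the base, we can embed its fibres simultaneously as above. Their Hilbert points lie in one component $\mathcal H_Z$ of $\mathcal H$.

The smooth members of $\mathcal H_Z$ with ample canonical bundle form a nonempty open set. Its image in the moduli space is irreducible and contains a dense subset of $Z$, so the closure of the image is $Z$. Thus $\mathcal H_Z$ determines $Z$. Write $\mathcal W_Z$ for the corresponding variety in Theorem 4.1. By (5.1),
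$$\dim Z\le\dim\mathcal W_Z\le CV,\qquad\nu(n,V)\le\sum_Z\deg\mathcal W_Z\le V^{CV}.\tag{5.2}$$

The same argument applies to canonical models of surfaces of general type. They are normal with rational double points, and $5K$ is very ample [Bo]. Their singularities are isolated and have embedding dimension three, so they embed in $\mathbb P^5$. Having at most rational double points and an ample canonical class is an open condition in flat families. This proves the upper bound in (2).

**The lower bound.** Manifolds in one component are deformation equivalent, hence diffeomorphic. So all the remaining assertions follow once we find $V^{cV}$ different fundamental groups. We follow the method of [BGLM].

Let $\ell_1,\dots,\ell_6$ define the lines joining four general points of $\mathbb P^2$. Let $M_0$ be the minimal resolution of the cover of $\mathbb P^2$ obtained by adjoining the fifth roots of all ratios $\ell_i/\ell_j$. Hirzebruch [Hi] showed that $M_0$ is a compact quotient of the complex two-ball.

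Three concurrent lines define a map from $M_0$ onto the Fermat quintic curve. After Stein factorization, this gives a surjection from $\Gamma=\pi_1(M_0)$ onto the fundamental group of a curve of genus at least six. So $\Gamma$ surjects onto the free group $\mathbb F_2$ of rank two.

**Lemma 5.1.** *The preimages in $\Gamma$ of the subgroups of index $k$ of $\mathbb F_2$ fall into at least $k!\,C^{-k}$ isomorphism classes.*

*Proof.* Let the first generator of $\mathbb F_2$ act on $\{1,\dots,k\}$ by a fixed $k$-cycle, and the second by an arbitrary permutation. The stabilizers of $1$ are $k!$ distinct subgroups of index $k$. It remains to show that at most $C^k$ subgroups of index $k$ in $\Gamma$ are isomorphic to a given one.

Let $M$ be the cover defined by the given subgroup. By Mostow rigidity, any isomorphic subgroup of index $k$ is conjugate to the image of $\pi_1(M)$ under a local isometry $M\to M_0$.

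Let $\rho$ be the injectivity radius of $M_0$. A maximal $\rho/10$-separated subset of $M$ has at most $Ck$ points. Fix a finite partition of $M_0$ into sets of diameter at most $\rho/10$. Suppose two local isometries send each of these points into the same member of the partition. Then they are everywhere within distance $3\rho/10$, so they are homotopic.

Thus at most $C^k$ conjugacy classes occur. Each contains at most $k$ subgroups. ∎

Let $B$ be a curve of genus two. For a cover $M$ of degree $k$, the product $X=M\times B^{n-2}$ has ample canonical bundle, and $K_X^n=V_1k$ for a constant $V_1$.

The groups $\pi_1(M)$ and $\pi_1(B)$ are centreless and directly indecomposable. A finite product of such groups determines its factors up to order. So non-isomorphic groups $\pi_1(M)$ give non-isomorphic groups $\pi_1(X)$. Taking $k=\lfloor V/V_1\rfloor$ in Lemma 5.1 completes the proof of Theorem 1.1. ∎

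## 6. The Weil-Petersson metric and proof of Theorem 1.2

For a smooth family $\mathcal X\to S$ of canonically polarized manifolds, let $\theta$ be the first Chern form of the metric on $K_{\mathcal X/S}$ given by the fibrewise Kähler-Einstein volume forms. We normalize $\omega_{WP}$ to be the fibre integral of $\theta^{n+1}$. This is a dimensional multiple of the usual $L^2$ metric. By (5.2), a change of this multiple changes volumes by a factor $e^{O(V)}$, which does not affect Theorem 1.2.

A *stable family* is a flat projective family whose fibres are semi-log canonical and whose relative canonical class is $\mathbb Q$-Cartier and relatively ample. Its CM class $\lambda$ is the Deligne pairing of $n+1$ copies of $K_{\mathcal X/S}$. We use the following result of Song, Sturm and Wang [SSW, Theorems 1.2 and 1.3, and §9]. The nefness statement is originally due to Fujino.

**Theorem 6.1.** *Let $\mathcal X\to S$ be a stable family over a smooth projective variety of dimension $k$, smooth over a dense open set $S^\circ$. Then $K_{\mathcal X/S}$ and $\lambda$ are nef, and*
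$$\int_{S^\circ}\omega_{WP}^k=\lambda^k .$$

**Proposition 6.1.** *Let $Z$ be a component of dimension $k$, and let $d$ be as in (5.1). Then*
$$\int_Z\omega_{WP}^k\le\big((n+2)d^{\,n+1}\big)^k\deg\mathcal W_Z .$$

*Proof.* We may assume $k\ge1$. A dense open subset of $\mathcal W_Z$ carries a smooth family whose moduli map dominates $Z$. Cut $\mathcal W_Z$ by a general affine subspace of codimension $\dim\mathcal W_Z-k$ through a general point. We obtain an irreducible subvariety which is generically finite over $Z$ and has degree at most $\deg\mathcal W_Z$. Let $S_0$ be its projective closure.

By stable reduction [K3] (see also [SSW, §7]), there is a generically finite surjection $\psi:S\to S_0$, with $S$ smooth and projective, such that the pulled back family extends to a stable family $\mathcal X\to S$.

Put $A=\psi^*\mathcal O(1)$. The coefficients of the polynomial $F$ become sections of $A$. They define a divisor of class $dH+A$ in $\mathbb P^{n+1}\times S$, where $H$ is the hyperplane class. Its general fibre is birational to that of $\mathcal X$.

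Let $B\subset S$ be a curve which is a general complete intersection of very ample divisors. We claim that
$$\lambda\cdot B\le(n+2)d^{\,n+1}\,A\cdot B.\tag{6.1}$$

The restriction $\mathcal X_B$ has smooth general fibre and semi-log canonical special fibres. By inversion of adjunction it has canonical singularities (cf. [SSW, Lemma 3.2]). Since $K_{\mathcal X_B/B}$ is nef,
$$\lambda\cdot B=K_{\mathcal X_B/B}^{n+1}=\mathrm{vol}(K_{\mathcal X_B/B}).$$

Restrict the divisor above to $B$ and remove its vertical components. This gives an integral hypersurface $Y\subset\mathbb P^{n+1}\times B$, birational to $\mathcal X_B$ over $B$. Its class is $dH+A'$, where $0\le\deg A'\le A\cdot B$.

Because $\mathcal X_B$ is canonical, its relative pluricanonical forms remain regular on the normalization $Y^\nu$. By adjunction, $K_{Y^\nu/B}$ is the pullback of $(d-n-2)H+A'$ minus the effective conductor. Therefore
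$$\mathrm{vol}(K_{\mathcal X_B/B})\le\mathrm{vol}\big((dH+A')|_Y\big)=(dH+A')^{n+2}=(n+2)d^{\,n+1}\deg A' .$$
This proves (6.1).

The nef classes $\lambda$ and $A$ are limits of ample rational classes. So (6.1) gives
$$\lambda^{j+1}A^{k-j-1}\le(n+2)d^{\,n+1}\,\lambda^jA^{k-j},\qquad0\le j<k .$$
The moduli map from $S$ to $Z$ has degree at least $\deg\psi$. By Theorem 6.1,
$$\deg\psi\int_Z\omega_{WP}^k\le\lambda^k\le\big((n+2)d^{\,n+1}\big)^kA^k .$$
Since $A^k=\deg\psi\cdot\deg S_0$, the proposition follows. ∎

**Proof of Theorem 1.2.** The upper bound follows from Proposition 6.1 and (5.2).

For the lower bound, consider products $X=B_1\times\dots\times B_n$ of curves of genera $g_1=\gamma\ge3$ and $g_2=\dots=g_n=2$. Then $K_X^n=n!\,2^n(\gamma-1)$. The Künneth formula gives $H^1(T_X)=\bigoplus H^1(T_{B_i})$. So these products are dense in a component $Z$, and the map $\mathcal M_\gamma\times\mathcal M_2^{n-1}\to Z$ has degree $(n-1)!$.

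Let $\omega_i$ be the Weil-Petersson form of the $i$-th factor. Integration along the fibres gives
$$\omega_{WP}=\frac{(n+1)!}2\sum_i\prod_{j\ne i}(2g_j-2)\,\omega_i\ \ge\ \sum_i\omega_i .$$
Hence $\mathrm{Vol}_{WP}(Z)\ge c\,\mathrm{Vol}_{WP}(\mathcal M_\gamma)$. By [ST], $\mathrm{Vol}_{WP}(\mathcal M_\gamma)\ge c^\gamma(2\gamma)!$. Take the largest $\gamma$ with $K_X^n\le V$. ∎

## 7. Families of curves and proof of Theorem 1.3

In this section all constants are absolute. We use the finiteness theorem of Parshin and Arakelov and the following two known results.

- **Rigidity** [Ar]. Let $T$ be a smooth irreducible curve. Consider a smooth projective family of curves of genus $h\ge2$ over $(B\setminus S)\times T$. If one of its restrictions to $B\setminus S$ is non-isotrivial, then all of them are isomorphic.
- **The canonical class inequality** [Ta]. A non-isotrivial relatively minimal fibration $\widetilde X\to B$ of genus $h\ge2$, smooth outside $S$, satisfies $K^2_{\widetilde X/B}\le Ch(q+s)$.

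We may assume $q\ge2$. Otherwise, pull back to a double cover of genus two. This at most doubles $s$. By Galois descent and the Hurwitz bound on automorphisms, at most $84(h-1)$ families have the same pullback.

The relatively minimal model of each family is now a minimal surface of general type, with
$$K_{\widetilde X}^2=K^2_{\widetilde X/B}+8(h-1)(q-1)\le Cv .$$
Its canonical model $X$ maps to $B$ and agrees with the family over $B\setminus S$.

Fix an embedding $B\subset\mathbb P^3$ of degree $2q+1$. Using $5K_X$ and the Segre embedding, we obtain
$$X\subset\mathbb P^5\times B\subset\mathbb P^{23}.$$
The degree and sectional genus satisfy $d\le Cv$ and $g\le d+1$. Choose coordinates in which all of these finitely many surfaces are in general position. There are at most $Cv^2$ pairs $(d,g)$, so we may fix one.

**Lemma 7.1.** *Let $\mathcal R$ be the set of $z\in\mathcal V$ such that $X_z\subset\mathbb P^5\times B$ and $X_z\to B$ is smooth over $B\setminus S$. Then $\mathcal R$ is a union of at most $v^C$ sets, each Zariski open in a set defined by polynomials of degree at most $v^C$.*

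*Proof.* Call a matrix *small* if its size is at most $v^C$ and its entries are polynomials in $z$ of degree at most $v^C$.

A form $P$ of degree $l\le Cv$ vanishes on $X_z$ exactly when
$$F_y^{\,l}\,P(x,t,y,-G/F_y)$$
has zero remainder on division by the monic polynomial $F$. So the space $I_l$ of such forms is the kernel of a small matrix. Since $\mathbb P^5\times B$ is cut out by forms of degree $2q+1$, the condition $X_z\subset\mathbb P^5\times B$ is given by equations of degree at most $v^C$. Assume that it holds.

The space $I_d$ contains the equations of the cones over general projections of $X_z$ to hypersurfaces. So it cuts out $X_z$ as a set, and as a scheme at every smooth point.

Let $a\in\mathbb C^6$ and $b\in\mathbb C^4$ be homogeneous coordinates on the two factors. The locus where $X_z\to B$ is not smooth is then cut out by the following polynomials, of degree at most $8d$:
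$$P(a\otimes b),\qquad\text{the }4\times4\text{ minors of }\Big(\frac{\partial P_i(a\otimes b)}{\partial a_j}\Big),\qquad P,P_1,\dots,P_4\in I_d.\tag{7.1}$$

Choose four forms $\phi_j(b)$ of degree $s+1$ whose common zero set in $\mathbb P^3$ is $S$. Smoothness over $B\setminus S$ means that every $a_i\phi_j(b)$ vanishes on the zero set of (7.1) in $\mathbb C^{10}$. By the effective Nullstellensatz in ten variables [K2], there is a fixed exponent $\tau\le v^C$ for which this is equivalent to the following condition: each $(a_i\phi_j)^\tau$ is a combination of the polynomials (7.1) with coefficients of degree at most $v^C$.

The minors are multilinear in $P_1,\dots,P_4$, and $I_d^{\otimes4}$ is also the kernel of a small matrix. So these combinations form a space $\beta(\ker L(z))$, where $L$ is small and $\beta$ is a fixed linear map of size at most $v^C$. A vector $u$ lies in this space exactly when $(0,u)$ lies in the image of $L'=(L,\beta)$.

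Our condition therefore reads $\operatorname{rank}L'=\operatorname{rank}L''$, where $L''$ is $L'$ with $24$ constant columns added. For each possible rank $\rho\le v^C$, the locus
$$\{\operatorname{rank}L''\le\rho\}\cap\{\operatorname{rank}L'\ge\rho\}$$
has the required form. Together with Lemma 4.1, this proves the lemma. ∎

**Proof of Theorem 1.3.** Each family gives a point $\Theta(X)\in\mathcal Y\cap\mathcal R$, with $\mathcal Y$ as in Proposition 4.1. By Lemmas 2.1 and 7.1, $\mathcal Y\cap\mathcal R$ is a union of at most $v^{Cv}$ irreducible locally closed sets.

Suppose that two families give points of the same set. Join the points by an irreducible curve in that set, and apply Lemma 4.2 to its normalization. Restrict to the open subset $T$ over which the fibres are normal. It contains preimages of both points.

We obtain a flat family in $\mathbb P^5\times B\times T$ whose fibres are smooth over $B\setminus S$. It is therefore smooth over $(B\setminus S)\times T$. By rigidity, the two families are isomorphic. This proves the upper bound.

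For the lower bound we use the covers $M\to M_0$ of degree $k$ in Lemma 5.1. They were constructed from one triple point of the line arrangement. Let $f:M_0\to Q$ be the fibration with connected fibres defined by another triple point.

A general fibre $E$ of $f$ dominates the base of the first fibration. So the image of $\pi_1(E)$ in $\mathbb F_2$ has some finite index $e$, and the preimage of $E$ in $M$ has at most $e$ components.

In the Stein factorization $M\to B\to Q$, the cover $B\to Q$ therefore has degree at most $e$. It is unramified outside the critical values of $f$, so only finitely many covers occur. Let $S\subset B$ be the preimage of the critical values. Then $M\to B$ is smooth over $B\setminus S$, with fibre genus $h$ given by
$$h-1=\frac{k\,(g(E)-1)}{\deg(B/Q)}.$$

These families are non-isotrivial. Otherwise a product of two curves would dominate $M$, by a morphism since $M$ contains no rational curves. The images of the two fundamental groups would commute and generate a subgroup of finite index. Centralizers of nontrivial elements of $\pi_1(M)$ are cyclic, so one of the images would be trivial. The corresponding compact curves would then lift to the ball and be contracted, contradicting dominance.

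Finally, $M$ is the unique minimal model of the total space of its family. So surfaces with different fundamental groups give different families. By Lemma 5.1 and the pigeonhole principle, one pair $(B,S)$ carries at least $h^{ch}$ families for infinitely many $h$. ∎

## References

[An] M. T. Anderson, *Dehn filling and Einstein metrics in higher dimensions*, J. Differential Geom. 73 (2006).

[Ar] S. Ju. Arakelov, *Families of algebraic curves with fixed degeneracies*, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971).

[BGLM] M. Burger, T. Gelander, A. Lubotzky and S. Mozes, *Counting hyperbolic manifolds*, Geom. Funct. Anal. 12 (2002).

[Bo] E. Bombieri, *Canonical models of surfaces of general type*, Publ. Math. IHÉS 42 (1973).

[Ca] F. Catanese, *Chow varieties, Hilbert schemes and moduli spaces of surfaces of general type*, J. Algebraic Geom. 1 (1992).

[Cp] L. Caporaso, *On certain uniformity properties of curves over function fields*, Compositio Math. 130 (2002).

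[De] J.-P. Demailly, *A numerical criterion for very ample line bundles*, J. Differential Geom. 37 (1993).

[FM] S. Fomin and G. Mikhalkin, *Labeled floor diagrams for plane curves*, J. Eur. Math. Soc. 12 (2010).

[GLS] M. Giusti, G. Lecerf and B. Salvy, *A Gröbner free alternative for polynomial system solving*, J. Complexity 17 (2001).

[Gr] S. Grushevsky, *An explicit upper bound for Weil-Petersson volumes of the moduli spaces of punctured Riemann surfaces*, Math. Ann. 321 (2001).

[Ha] R. Hartshorne, *Algebraic Geometry*, Springer, 1977.

[He] G. Heier, *Uniformly effective Shafarevich conjecture on families of hyperbolic curves over a curve with prescribed degeneracy locus*, J. Math. Pures Appl. 83 (2004).

[Hi] F. Hirzebruch, *Arrangements of lines and algebraic surfaces*, in Arithmetic and Geometry II, Birkhäuser, 1983.

[HM] J. Harris and I. Morrison, *Moduli of Curves*, Springer, 1998.

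[Hz] J. Heintz, *Definability and fast quantifier elimination in algebraically closed fields*, Theoret. Comput. Sci. 24 (1983).

[K1] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[K2] J. Kollár, *Sharp effective Nullstellensatz*, J. Amer. Math. Soc. 1 (1988).

[K3] J. Kollár, *Families of Varieties of General Type*, Cambridge University Press, 2023.

[LLL] C.-H. Lee, C. Li and W. Liu, *Fillings of complete Kähler-Einstein metrics*, arXiv:2612.12428.

[Lv] S. L'vovsky, *Extensions of projective varieties and deformations I*, Michigan Math. J. 39 (1992).

[Ma] M. Manetti, *Iterated double covers and connected components of moduli spaces*, Topology 36 (1997).

[Pa] A. N. Parshin, *Algebraic curves over function fields I*, Izv. Akad. Nauk SSSR Ser. Mat. 32 (1968).

[SSW] J. Song, J. Sturm and X. Wang, *Riemannian geometry of Kähler-Einstein currents III: compactness of Kähler-Einstein manifolds of negative scalar curvature*, arXiv:2003.04709.

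[ST] G. Schumacher and S. Trapani, *Estimates of Weil-Petersson volumes via effective divisors*, Comm. Math. Phys. 222 (2001).

[Ta] S.-L. Tan, *On the invariants of base changes of pencils of curves II*, Math. Z. 222 (1996).
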